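\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
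\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}
\setenumerate{label=(\alph*), ref=(\alph*)}

\begin{document}
\title{A note on power savings for fields of rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $F$ be a number field with ring of integers $\cO$ and finite ad\`eles $\Af$, and let
$G\subseteq\GL_N$ be a connected reductive group over $F$, of dimension $d$ and absolute
rank $r\geq1$. For a nonzero ideal $\fn=\prod_v\fp_v^{n_v}$ of $\cO$, the principal
congruence subgroup $K(\fn)$ consists of the elements of
$K=G(\Af)\cap\GL_N(\widehat{\cO})$ which are congruent to $1$ modulo $\fn$. We write
$\omega(\fn)$ for the number of primes dividing $\fn$, we write $q_v$ for the norm of
$\fp_v$, and we set
\[
q_\fn=\prod_{v\mid\fn}q_v^{n_v},\qquad
q_\fn^\flat=\prod_{v\mid\fn}q_v^{\max(1,n_v-1)}.
\]
Thus $q_\fn^\flat\geq q_\fn^{1/2}$, and $q_\fn^\flat=q_\fn$ if $\fn$ is squarefree.

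Put $G_\infty=G(F\otimes_\Q\R)$. Let $K_\infty\subseteq G_\infty$ be a maximal compact
subgroup, and let $Z^+$ be the identity component of the group of real points of the
maximal $\Q$-split central torus of $\mathrm{Res}_{F/\Q}G$. Fix an irreducible complex
algebraic representation $\xi$ of $\mathrm{Res}_{F/\Q}G$. A cuspidal automorphic
representation $\pi=\pi_\infty\otimes\pi_f$ is \emph{$\xi$-cohomological} if $Z^+$ acts
trivially on $\pi_\infty\otimes\xi$ and the relative Lie algebra cohomology
\[
H(\pi_\infty)=H^*(\mathrm{Lie}\,G_\infty,K_\infty^\circ Z^+;\pi_\infty\otimes\xi)
\]
is nonzero. The \emph{family of level $\fn$} is the multiset $\cF(\fn)$ in which each
such $\pi$ is counted $m(\pi)\dim\pi_f^{K(\fn)}$ times, where $m(\pi)$ is the
multiplicity of $\pi$ in the cuspidal spectrum.

The \emph{field of rationality} $\Q(\pi)$ is the subfield of $\CC$ fixed by all
$\tau\in\Aut(\CC)$ for which $\pi_f^\tau=\pi_f\otimes_{\CC,\tau}\CC$ is isomorphic to
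$\pi_f$. For a real number $A\geq1$, we denote by $\cF^{\leq A}(\fn)$ the part of
$\cF(\fn)$ on which $[\Q(\pi):\Q]\leq A$.

Serre \cite[Thm.~5]{Ser97} proved that the eigenforms on $\Gamma_0(n)$ with coefficient
field of bounded degree have density zero, if $n$ tends to infinity and stays prime to a
fixed prime. He asked whether the auxiliary prime is needed. Shin and Templier
\cite[\S1.4]{ST14} studied the problem in higher rank, for principal levels, with the
multiplicities above and with $\xi$ of regular highest weight. For quasi-split classical
groups and for unitary groups they showed that $|\cF^{\leq A}(\fn)|/|\cF(\fn)|$ tends to
$0$ along a sequence of levels, provided some unramified prime either divides none of the
levels or divides them to an order tending to infinity. In the first case they save a
power of $\log|\cF(\fn)|$. For general linear and quasi-split classical groups, they
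also showed that $|\cF^{\leq A}(\fn)|$ stays bounded if the levels are supported on a
fixed finite set. Binder obtained density zero without an auxiliary prime for Hilbert
modular forms \cite{Bin17}, and then treated unitary groups \cite{Bin16}.

Two problems are left open in \cite[\S1.4]{ST14}. The first is to prove density zero for
every sequence of levels, for instance for $2,\ 2\cdot3,\ 2\cdot3\cdot5,\dots$ The second
is whether, for an arbitrary reductive group, one even has
$|\cF^{\leq A}(\fn)|=O(|\cF(\fn)|^\delta)$ with $\delta<1$. Both are settled by the
following estimate, which is uniform in $\fn$ and in $A$.

\begin{Theorem}\label{thm:main}
Put $\kappa=\max(2r+2,\,r[F:\Q])$. For every $\eps>0$ there is a constant $C$, depending
only on $F$, $G\subseteq\GL_N$, $\xi$ and $\eps$, such that for all nonzero ideals $\fn$
and all $A\geq1$,
\[
|\cF^{\leq A}(\fn)|\leq C\,A^{\kappa\,\omega(\fn)}\,(q_\fn^\flat)^{-r+\eps}\,[K:K(\fn)].
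\]
\end{Theorem}

\begin{Corollary}\label{cor:main}
Assume that $G_\infty/Z^+$ has a compact Cartan subgroup and that the highest weight of
$\xi$ is regular. Let $\eps>0$. The following holds as $q_\fn\to\infty$.
\begin{enumerate}
\item\label{it:fixed} For fixed $A$ one has
\[
|\cF^{\leq A}(\fn)|=O\bigl(|\cF(\fn)|^{1-\frac{r}{2d}+\eps}\bigr).
\]
Along squarefree levels the exponent can be replaced by $1-\frac rd+\eps$.
\item\label{it:growing} All but $O\bigl(|\cF(\fn)|^{1-\frac{r}{4d}+\eps}\bigr)$ members
of $\cF(\fn)$ satisfy
\[
[\Q(\pi):\Q]>q_\fn^{\,r/(4\kappa\,\omega(\fn))}\geq(\log q_\fn)^{r/(8\kappa)}.
\]
\end{enumerate}
\end{Corollary}

Part \ref{it:fixed} is the power saving asked for by Shin and Templier. It includes the
exceptional groups, and puts no condition on the primes dividing the level. The
hypotheses of the corollary are those of their discrete series families, and serve only
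to bound $|\cF(\fn)|$ from below. (Their families consist of discrete automorphic
representations, which in regular weight are cuspidal by \cite{Wal84}.) It matters that
the levels are principal: we obtain no power saving for $\Gamma_0(n)$, see
Section~\ref{sec:comments}.

We use neither Galois representations, nor endoscopy, nor the trace formula. In
Section~\ref{sec:loc} we show that, at each place dividing $\fn$, representations with a
small field of rationality meet only a small part of the regular representation of
$K/K(\fn)$. That ramified local components seldom have a small field of rationality is
an idea of \cite{ST14} and \cite{Bin16}, where it is carried out through general linear
groups. We argue instead on compact open subgroups, with Deligne--Lusztig theory for the
tame part and Howe's version of the orbit method for the wild part. In
Section~\ref{sec:glob} we embed the whole family in a bounded number of copies of the
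regular representation, and deduce the theorem.

\section{Local arguments}\label{sec:loc}
Let $v$ be a finite place of $F$. We write $\cO_v$ for the ring of integers of $F_v$,
$\fp=(\varpi)$ for its maximal ideal, and $k$ for its residue field, of characteristic
$p$ and cardinality $q$. We normalize $|\varpi|=q^{-1}$. Put
$K_v=G(F_v)\cap\GL_N(\cO_v)$, and let $K_v(n)$ be the subgroup of elements congruent to
$1$ modulo $\fp^n$.

For an irreducible smooth representation $\pi$ of $G(F_v)$, let
$\Stab(\pi)\subseteq\Aut(\CC)$ be the stabilizer of its isomorphism class, and let
$\Q(\pi)$ be the fixed field of $\Stab(\pi)$. Let $\Sigma_v(n,A)$ be the set of
irreducible representations of $K_v/K_v(n)$ which occur in some $\pi$ with
$[\Q(\pi):\Q]\leq A$. We measure it by
\[
\mu_v(n,A)=\frac1{[K_v:K_v(n)]}\sum_{\sigma\in\Sigma_v(n,A)}(\dim\sigma)^2\ \leq\ 1.
\]

\begin{Proposition}\label{prop:local}
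Let $0<s<r$. There is a constant $C$, depending only on $F$, $G\subseteq\GL_N$ and $s$,
such that for all $v$, all $n\geq1$ and all $A\geq1$,
\[
\mu_v(n,A)\leq C\,A^\kappa\,q^{-s\max(1,n-1)}.
\]
\end{Proposition}

\begin{proof}
We begin with two observations on an irreducible $\pi$ with $[\Q(\pi):\Q]\leq A$.

For $m\geq1$, let $H_m$ be the image of $\Stab(\pi)$ in
$\Gal(\Q(\zeta_m)/\Q)=(\Z/m)^\times$. Its fixed field is contained in $\Q(\pi)$, so
\begin{equation}\label{eq:index}
[(\Z/m)^\times:H_m]\leq A.
\end{equation}
Moreover, if a representation $\sigma$ of a compact open subgroup occurs in $\pi$, then
so does $\sigma^\tau$ for every $\tau\in\Stab(\pi)$.

Next, let $\sigma,\sigma'$ be irreducible representations of a compact open subgroup $J$
which both occur in $\pi$. Then there are $g\in G(F_v)$ and a nonzero linear map
$\phi:\sigma\to\sigma'$ with
\begin{equation}\label{eq:intertwine}
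\phi\circ\sigma(x)=\sigma'(gxg^{-1})\circ\phi\qquad\text{for all }x\in J\cap g^{-1}Jg.
\end{equation}
Indeed, realize $\sigma$ inside $\pi$ and choose a $J$-equivariant surjection
$e:\pi\to\sigma'$. The translates of $\sigma$ span $\pi$, so $\phi=e\circ\pi(g)|_\sigma$
is nonzero for some $g$. We may replace $g$ by any element of $JgJ$.

Call $v$ \emph{good} if $p$ is odd and unramified in $F$, and if the schematic closure
$\mathcal G$ of $G$ in $\GL_{N,\cO_v}$ is a reductive group scheme with connected
fibres. All but finitely many places are good. Let $W$ be the absolute Weyl group of $G$.

\begin{Claim}\label{cl:tame}
If $v$ is good, then $\mu_v(1,A)\leq 2^r\,(2A^2|W|^2)^{r+1}\,q^{-r}$.
\end{Claim}

\begin{proof}
Let $\sG$ be the special fibre of $\mathcal G$, so that $K_v/K_v(1)=\sG(k)$.
\begin{enumerate}[leftmargin=*]
\item We recall what we need from \cite{DL76}. To a maximal $k$-torus $T\subseteq\sG$
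and a character $\theta$ of $T(k)$ is attached a virtual character $R_T^\theta$ of
$\sG(k)$. By the character formula \cite[4.2]{DL76}, one has
$\tau\circ R_T^\theta=R_T^{\tau\circ\theta}$ for $\tau\in\Aut(\CC)$. There are signs
$\epsilon_T$ such that
\begin{equation}\label{eq:DL}
\epsilon_TR_T^\theta(1)=\frac{|\sG(k)|_{p'}}{|T(k)|},\qquad
\mathrm{reg}=\frac1{|\sG(k)|_p}\sum_{(T,\theta)}\epsilon_TR_T^\theta,
\end{equation}
where $\mathrm{reg}$ is the regular character \cite[7.1, 7.5]{DL76}.

Two pairs $(T,\theta)$ are geometrically conjugate if, for some finite extension $k'$ of
$k$, they become $\sG(k')$-conjugate when the characters are composed with the norm maps
$T(k')\to T(k)$. These maps are surjective, so the order of $\theta$ depends only on the
geometric class. Virtual characters from different geometric classes have no common
constituent \cite[6.3]{DL76}. Hence the irreducible representations of $\sG(k)$ are
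partitioned into \emph{series}, indexed by the geometric classes. Finally, let $M$ be a
Levi subgroup of a parabolic $k$-subgroup $P$, and let $\nu$ be an irreducible
representation of $M(k)$ in the series of $(T,\theta)$. Then all constituents of the
representation induced by $\nu$ from $P(k)$ to $\sG(k)$ lie in the series of
$(T,\theta)$ \cite[Prop.~15.7]{CE04}.

\item\label{it:series} Two irreducible representations $\sigma,\sigma'$ of $\sG(k)$ which
occur in the same $\pi$ lie in the same series. The argument is the usual one for types
of depth zero, compare \cite{MP96}. By the Cartan decomposition, \eqref{eq:intertwine}
holds with $J=K_v$ and $g=\lambda(\varpi)$, for a cocharacter $\lambda$ of $\mathcal G$
defined over $\cO_v$. Let $MU$ and $MU^-$ be the parabolic subgroups attached to
$\lambda$ and $\lambda^{-1}$. Then $g$ centralizes $M$, and
\[
gU(\cO_v)g^{-1}\subseteq K_v(1),\qquad g^{-1}U^-(\cO_v)g\subseteq K_v(1).
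\]
Since $M$, $U$ and $U^-$ are smooth, their $k$-points lift to $\cO_v$. So $\phi$ induces
a nonzero $M(k)$-equivariant map from the $U(k)$-coinvariants of $\sigma$ to the
$U^-(k)$-invariants of $\sigma'$. Let $\nu$ be an irreducible constituent of its image.
By Frobenius reciprocity, $\sigma$ and $\sigma'$ occur in the representations induced by
$\nu$ from $MU(k)$ and from $MU^-(k)$ respectively. They therefore lie in the same
series.

\item Let $\sigma\in\Sigma_v(1,A)$ occur in $\pi$, with $[\Q(\pi):\Q]\leq A$. Choose
$(T,\theta)$ such that $\sigma$ is a constituent of $R_T^\theta$, and let $m$ be the
order of $\theta$. By \ref{it:series} applied to $\sigma$ and $\sigma^\tau$, the pair
$(T,\theta^a)$ is geometrically conjugate to $(T,\theta)$ for every $a\in H_m$. Choose one
field $k'$ which works for all $a$. The $\theta^a$ then give $|H_m|$ distinct characters
of $T(k')$ in a single orbit of the normalizer of $T$. Hence $|H_m|\leq|W|$, and
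\eqref{eq:index} yields $|(\Z/m)^\times|\leq A|W|$. As $|(\Z/m)^\times|\geq\sqrt{m/2}$, we
obtain
\[
m\leq B:=2A^2|W|^2.
\]

\item Project the second identity of \eqref{eq:DL} onto the series for which $\theta$
has order at most $B$, and evaluate at $1$. Dividing by the value at $1$ of the full
identity, we find that $\mu_v(1,A)$ is at most the average, over all $T$, of
\[
\frac{|\{\theta:\theta\text{ has order at most }B\}|}{|T(k)|}.
\]
The group $T(k)$ embeds in $(\bar k^\times)^r$, so it has at most $m^r$ characters of
order $m$. The numerator is thus at most $B^{r+1}$. The denominator is at least
$(q-1)^r\geq(q/2)^r$. \qedhere
\end{enumerate}
\end{proof}

For higher levels we need some notation. Let $\fg$ be the Lie algebra of $G$, and put
$\fg_v=(\fg\otimes F_v)\cap M_N(\cO_v)$. For an $\cO_v$-lattice $L\subseteq\fg\otimes F_v$,
let $L^\vee\subseteq\fg^*\otimes F_v$ be the dual lattice. By Chevalley's theorem, the
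ring $\Sym(\fg)^G$ of invariant polynomials on $\fg^*$ is freely generated by homogeneous
elements $f_1,\dots,f_r$, of degrees $d_1,\dots,d_r\geq1$. We scale them once and for all
so that they lie in the symmetric algebra of $\fg\cap M_N(\cO)$. They then have integral
coefficients on every $\fg_v^\vee$. Put $h=\max_id_i$ and $\|f(Y)\|=\max_i|f_i(Y)|$, and
let
\[
I_v(s)=\int_{\fg_v^\vee}\|f(Y)\|^{-s}\,dY,\qquad\text{where }\vol(\fg_v^\vee)=1.
\]
Let $\bp=p$ if $p$ is odd and $\bp=4$ if $p=2$. Define $c=c_v$ by $2\bp\cO_v=\fp^c$. Thus
$c=1$ if $v$ is good.

\begin{Claim}\label{cl:wild}
For every $v$ and every $n>c$, one has
\[
\mu_v(n,A)\leq I_v(s)\,(4Ah)^{r[F:\Q]}\,q^{-s(n-c)}.
\]
\end{Claim}

\begin{proof}
Put $L=\bp\fg_v$, so that $[L,L]\subseteq\bp L$ and $2L=\fp^c\fg_v$. Whenever
$\fp^j\subseteq\bp\cO_v$, the matrix exponential is a bijection from $\fp^j\fg_v$ onto
$K_v(j)$. In particular $J=\exp(L)$ is a subgroup of $K_v$ containing $K_v(n)$.
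\begin{enumerate}[leftmargin=*]
\item\label{it:orbit} We use the orbit method, due to Howe \cite{How77}, in the following
form; see \cite[Thm.~2.6]{BS08} for odd $p$ and \cite[Thm.~2.12]{JZ06} for $p=2$. Let
$L'\subseteq L$ be a lattice with $[L',L']\subseteq\bp L'$, so that $\exp(L')$ is a
uniform pro-$p$ group, and let $\rho$ be an irreducible smooth representation of
$\exp(L')$. Then the function $x\mapsto\tr\rho(\exp x)$ on $2L'$ is a positive multiple
of the sum of the characters of $2L'$ in a single $\exp(L')$-orbit. In particular, for
every finite-dimensional smooth representation of $\exp(L')$, this function has
nonnegative Fourier coefficients.

Fix a character $\psi$ of $F_v$ which is trivial on $\cO_v$ but not on $\fp^{-1}$. For an
irreducible representation $\rho$ of $J/K_v(n)$, let $\Omega(\rho)$ be the set of
$X\in\fg^*\otimes F_v$ such that $\psi\circ X|_{2L}$ belongs to the orbit attached to
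$\rho$. It is the union of one $J$-orbit of cosets of $(2L)^\vee=\fp^{-c}\fg_v^\vee$. Since
$\tr\rho(\exp x)=\dim\rho$ on $\fp^n\fg_v$, positivity of the coefficients forces
$\Omega(\rho)\subseteq\fp^{-n}\fg_v^\vee$. Therefore
\[
f_i(\rho):=f_i(\varpi^nX)\bmod\fp^{n-c}\ \in\ \cO_v/\fp^{n-c}
\]
does not depend on the choice of $X\in\Omega(\rho)$.

\item\label{it:howe} If $\rho$ and $\rho'$ occur in the same $\pi$, then
$f_i(\rho)=f_i(\rho')$ for all $i$. This follows from Howe's intertwining criterion,
whose proof we recall. Take $g$ as in \eqref{eq:intertwine}, and put
$L'=L\cap\Ad(g^{-1})L$. Then $[L',L']\subseteq\bp L'$. The representations $\rho$ and
$x\mapsto\rho'(gxg^{-1})$ of $\exp(L')$ have a common irreducible constituent. By
\ref{it:orbit} applied to $L'$, their traces on $2L'$ have a common nonzero Fourier
coefficient. So there are $X\in\Omega(\rho)$ and $X'\in\Omega(\rho')$ with
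\[
X-g^{-1}X'\in(2L')^\vee=(2L)^\vee+g^{-1}(2L)^\vee,
\]
where $g$ acts by the coadjoint action. After changing $X$ and $X'$ within their cosets
modulo $(2L)^\vee$, we have $X'=gX$. The assertion follows, since $f_i$ is invariant.

\item\label{it:small} Let $\rho$ occur in $\pi$, with $[\Q(\pi):\Q]\leq A$. If
$\tau\in\Aut(\CC)$ acts on the roots of unity of $p$-power order by $a\in\Z_p^\times$,
then $\Omega(\rho^\tau)=a\,\Omega(\rho)$, and so $f_i(\rho^\tau)=a^{d_i}f_i(\rho)$. By
\ref{it:howe},
\[
(a^{d_i}-1)f_i(\rho)=0\quad\text{in }\cO_v/\fp^{n-c},\qquad\text{for all }a\in H_{p^n}.
\]
Let $b$ be a primitive root modulo $p^2$ if $p$ is odd, and let $b=5$ if $p=2$. The order
of $b$ modulo $p^e$ is at least $p^e/4$ for every $e$. Hence
$|b^l-1|\geq(4l)^{-[F:\Q]}$ for every integer $l\geq1$. By \eqref{eq:index} we may take
$a=b^j$ with $1\leq j\leq A$. It follows that
\[
\|f(\varpi^nX)\|\leq\eta:=(4Ah)^{[F:\Q]}\,q^{c-n}\qquad\text{for all }X\in\Omega(\rho).
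\]

\item Let $R$ be the regular representation of $K_v/K_v(n)$, and let $R'\subseteq R$ be
the sum of the isotypic components belonging to $\Sigma_v(n,A)$. Thus
$\mu_v(n,A)=\dim R'/\dim R$. On $2L$, the function $\tr R(\exp x)$ is $\dim R$ times the
characteristic function of $\fp^n\fg_v$. So its Fourier coefficient at each
$X\in\fp^{-n}\fg_v^\vee/\fp^{-c}\fg_v^\vee$ equals $q^{-d(n-c)}\dim R$. By \ref{it:orbit}
applied to $R'$ and to $R/R'$, the coefficients of $\tr R'(\exp x)$ lie between $0$ and
this number. By \ref{it:small}, they vanish unless $\|f(\varpi^nX)\|\leq\eta$ on the whole
coset. Evaluating at $x=0$ gives
\[
\mu_v(n,A)\leq\vol\{Y\in\fg_v^\vee:\|f(Y)\|\leq\eta\}\leq\eta^sI_v(s).\qedhere
\]
\end{enumerate}
\end{proof}

By Lemma~\ref{lem:integral} below, $I_v(s)$ is bounded independently of $v$. For good
$v$, the proposition now follows from Claim~\ref{cl:tame} if $n=1$, and from
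Claim~\ref{cl:wild} if $n\geq2$. At each of the finitely many other places we use
Claim~\ref{cl:wild} for $n>c_v$ and the bound $\mu_v(n,A)\leq1$ for $n\leq c_v$. This
costs at most the constant factor $q_v^{rc_v}$.
\end{proof}

\begin{Lemma}\label{lem:integral}
For $0<s<r$ one has $\sup_vI_v(s)<\infty$.
\end{Lemma}

\begin{proof}
Identify $\fg^*$ with $\fg$ by an invariant form. The ideal $(f_1,\dots,f_r)$ defines the
nilpotent cone. This is a geometrically integral normal complete intersection of
codimension $r$ \cite{Kos63}, with rational singularities \cite{Hes76}. The jet schemes of
a local complete intersection variety with rational singularities are irreducible
\cite[Thm.~0.1]{Mus01}; the application to the nilpotent cone is due to Eisenbud and
Frenkel, in the appendix to that paper. So the $m$-th jet scheme has dimension
$\delta_m=(m+1)(d-r)$. By \cite[Cor.~0.2]{Mus02}, the log canonical threshold of the ideal
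is $d-\sup_m\delta_m/(m+1)=r$.

Choose a log resolution $\beta:V\to\fg^*$ of the ideal over $F$. Write
$\sum_jN_jE_j$ for the divisor of its pullback, and $\sum_j(\nu_j-1)E_j$ for the relative
canonical divisor, where $\sum_jE_j$ has simple normal crossings. The value of the
threshold gives $\nu_j\geq rN_j$. As $\nu_j\geq1$, we get $e_j:=\nu_j-sN_j>0$ for all $j$.
We compute $I_v(s)$ on the compact manifold $\beta^{-1}(\fg_v^\vee)\subseteq V(F_v)$. In
suitable local coordinates the integrand is a constant times $\prod_j|y_j|^{e_j-1}$, where
the product is over the $E_j$ through the given point. Hence $I_v(s)<\infty$ for every $v$.

For uniformity we follow Denef's computation \cite{Den87}. For almost all $v$, the
resolution extends to a smooth $\cO_v$-scheme, proper over the affine space
$\fg_v^\vee$, on which $\sum_jE_j$ has relative simple normal crossings and the two
divisor formulas persist. Then $\beta^{-1}(\fg_v^\vee)=V(\cO_v)$. Let $z\in V(k)$, and let
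$D$ be the set of $j$ with $z\in E_j$. The points reducing to $z$ form a polydisc $\fp^d$,
which contributes
\[
q^{|D|-d}\prod_{j\in D}\int_{\fp}|y|^{e_j-1}dy
=q^{|D|-d}\prod_{j\in D}\frac{1-q^{-1}}{q^{e_j}-1}
\leq q^{|D|-d}\prod_{j\in D}\frac1{2^{e_j}-1}.
\]
For given $D$, the points $z$ lie on the reduction of the fixed variety
$\bigcap_{j\in D}E_j$, which is empty or of dimension $d-|D|$. Their number is
$O(q^{d-|D|})$, uniformly in $v$. Summing over the finitely many sets $D$ proves the lemma.
\end{proof}

\section{Global arguments}\label{sec:glob}
From now on, constants may depend on $F$, $G\subseteq\GL_N$ and $\xi$, but not on $\fn$. We
use the following notation.
\begin{itemize}[leftmargin=*]
\item Let $X=G_\infty/K_\infty^\circ Z^+$. It has finitely many components, all
contractible. Let $H(\fn)$ be the total cohomology of
\[
G(F)\backslash\bigl(X\times G(\Af)/K(\fn)\bigr)
\]
with coefficients in the sheaf defined by $\xi$. The group $K/K(\fn)$ acts on it.
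\item Let $R(\fn)$ be the space of complex functions on $K/K(\fn)$, with its commuting
left and right actions of $K$.
\item The group $G(F)$ has finitely many orbits on $\pi_0(X)\times G(\Af)/K$. Choose
representatives, with second components $g_1K,\dots,g_tK$ and $g_1=1$. Their stabilizers
are the arithmetic groups $\Gamma_j=G(F)\cap G_\infty^\circ\cap g_jKg_j^{-1}$. We let
$\gamma\in\Gamma_j$ act on $R(\fn)$ through left translation by $g_j^{-1}\gamma g_j$.
\end{itemize}

\begin{Proposition}\label{prop:regular}
There is an integer $C_0$ such that, for every $\fn$, the representation
\[
\bigoplus_\pi\bigl(\pi_f^{K(\fn)}\bigr)^{\oplus m(\pi)}
\]
of $K/K(\fn)$ embeds in $R(\fn)^{\oplus C_0}$. Here $\pi$ runs over the
$\xi$-cohomological cuspidal representations.
\end{Proposition}

\begin{proof}
By Borel's theorem \cite[Cor.~5.5]{Bor81}, cuspidal cohomology injects into cohomology.
That is, there is a $K$-equivariant injection
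\begin{equation}\label{eq:cusp}
\bigoplus_\pi\bigl(H(\pi_\infty)\otimes\pi_f^{K(\fn)}\bigr)^{\oplus m(\pi)}
\hookrightarrow H(\fn).
\end{equation}
So it is enough to embed $H(\fn)$. The groups $\Gamma_j$ act properly on $X$, and our
coefficients have characteristic $0$. Hence
\begin{equation}\label{eq:groupcoh}
H(\fn)\cong\bigoplus_{j=1}^tH^*\bigl(\Gamma_j,\xi\otimes R(\fn)\bigr),
\end{equation}
where $K$ acts by right translation on $R(\fn)$, and only degrees at most $\dim X$
contribute. Arithmetic groups are of type $\mathrm{FP}_\infty$ \cite[\S11]{BS73}. So the
trivial $\CC[\Gamma_j]$-module has a resolution by free modules of finite ranks
$b_{0j},b_{1j},\dots$, which we choose independently of $\fn$. The $K$-module
$H^i(\Gamma_j,\xi\otimes R(\fn))$ is then a subquotient of a sum of $b_{ij}\dim\xi$ copies
of $R(\fn)$. Representations of $K/K(\fn)$ are semisimple, so we may take
$C_0=\dim\xi\cdot\sum_j\sum_{i\leq\dim X}b_{ij}$.
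\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<r$. We have $K/K(\fn)=\prod_{v\mid\fn}K_v/K_v(n_v)$. An automorphism
of $\CC$ which fixes the class of $\pi_f$ fixes the class of each $\pi_v$, so
$\Q(\pi_v)\subseteq\Q(\pi)$. Thus, if $[\Q(\pi):\Q]\leq A$, every irreducible constituent
of $\pi_f^{K(\fn)}$ has the form $\sigma=\bigotimes_{v\mid\fn}\sigma_v$ with
$\sigma_v\in\Sigma_v(n_v,A)$. The $\sigma$-isotypic part of $R(\fn)$ has dimension
$(\dim\sigma)^2$. Proposition~\ref{prop:regular}, followed by
Proposition~\ref{prop:local} with $s=r-\eps/2$, gives
\[
\frac{|\cF^{\leq A}(\fn)|}{[K:K(\fn)]}
\leq C_0\prod_{v\mid\fn}\mu_v(n_v,A)
\leq C_0\,(CA^\kappa)^{\omega(\fn)}\,(q_\fn^\flat)^{-r+\eps/2}.
\]
Since $C\leq q_v^{\eps/2}$ for all but finitely many $v$, the factor $C^{\omega(\fn)}$ is
at most a constant times $(q_\fn^\flat)^{\eps/2}$.
\end{proof}

For the corollary we need a weak form of the limit multiplicity formula. As our levels
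need not form a tower, we include the Euler characteristic argument, which goes back to
Rohlfs and Speh \cite{RS87}.

\begin{Lemma}\label{lem:lower}
Under the hypotheses of Corollary~\ref{cor:main}, there is $c_0>0$ such that
$|\cF(\fn)|\geq c_0[K:K(\fn)]$ for all but finitely many $\fn$.
\end{Lemma}

\begin{proof}
The interior cohomology is the kernel of restriction to the Borel--Serre boundary. Since
the highest weight of $\xi$ is regular, it equals the image of \eqref{eq:cusp}
\cite[Cor.~2.3]{Sch94}. Only finitely many $\pi_\infty$ have $H(\pi_\infty)\neq0$, so the
dimension of $H(\pi_\infty)$ is bounded. It therefore suffices to bound from below the
interior part of the summand $j=1$ of \eqref{eq:groupcoh}.

Write $\Gamma=\Gamma_1$, and put $\Delta(\fn)=\Delta\cap K(\fn)$ for a subgroup
$\Delta\subseteq\Gamma$. By Shapiro's lemma,
\begin{equation}\label{eq:shapiro}
\dim H^i\bigl(\Delta,\xi\otimes R(\fn)\bigr)
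=\frac{[K:K(\fn)]}{[\Delta:\Delta(\fn)]}\,\dim H^i\bigl(\Delta(\fn),\xi\bigr).
\end{equation}
The elements of finite order of $\GL_N(\cO)$ have only finitely many characteristic
polynomials, so $\Gamma(\fn)$ is torsion-free for almost all $\fn$. For such $\fn$, the
Euler characteristic of $H^*(\Gamma,\xi\otimes R(\fn))$ is
$\chi(\Gamma)\dim\xi\,[K:K(\fn)]$, where $\chi(\Gamma)\in\Q$ is the virtual Euler
characteristic. It is nonzero by Harder's Gauss--Bonnet formula \cite{Har71}, because
$G_\infty/Z^+$ has a compact Cartan subgroup.

It remains to see that the boundary cohomology has dimension $o([K:K(\fn)])$. By the
spectral sequence of the covering of the boundary by its closed faces \cite{BS73}, this
dimension is at most $\sum_P\dim H^*(\Gamma\cap P,\xi\otimes R(\fn))$. Here $P$ runs over
the finitely many $\Gamma$-classes of proper parabolic $F$-subgroups. Let $U$ be the
unipotent radical of $P$, and put $\Delta=\Gamma\cap U$. The group $\Delta(\fn)$ is an
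iterated extension of at most $d[F:\Q]$ infinite cyclic groups, so
$\dim H^*(\Delta(\fn),\xi)\leq2^{d[F:\Q]}\dim\xi$. The quotient $(\Gamma\cap P)/\Delta$ is
an arithmetic group which does not depend on $\fn$. The Hochschild--Serre spectral sequence
and \eqref{eq:shapiro} now give
\[
\dim H^*\bigl(\Gamma\cap P,\xi\otimes R(\fn)\bigr)
=O\left(\frac{[K:K(\fn)]}{[\Delta:\Delta(\fn)]}\right).
\]
Finally, fix $u\neq1$ in $\Delta$. If $[\Delta:\Delta(\fn)]\leq b$, then the element
$u^{b!}\neq1$ is congruent to $1$ modulo $\fn$, and this happens for only finitely many
$\fn$. Hence $[\Delta:\Delta(\fn)]$ tends to infinity with $q_\fn$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Proposition~\ref{prop:regular} and Lemma~\ref{lem:lower}, the ratio
$|\cF(\fn)|/[K:K(\fn)]$ lies between $c_0$ and $C_0$ for almost all $\fn$. At a good place,
\[
[K_v:K_v(n)]=|\sG(k)|\,q_v^{d(n-1)}\leq2^dq_v^{dn}.
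\]
At each of the other places the exponential shows that $[K_v:K_v(n)]=O(q_v^{dn})$. So
$|\cF(\fn)|=O(q_\fn^{d+\eps})$ for every $\eps>0$. Part \ref{it:fixed} now follows from
Theorem~\ref{thm:main}, because $q_\fn^\flat\geq q_\fn^{1/2}$ in general and
$q_\fn^\flat=q_\fn$ for squarefree $\fn$.

For \ref{it:growing}, apply the theorem with $A=q_\fn^{r/(4\kappa\omega)}$, where
$\omega=\omega(\fn)$. It gives
$|\cF^{\leq A}(\fn)|=O(q_\fn^{-r/4+\eps}|\cF(\fn)|)$, which is the required bound on the
number of exceptions. It remains to check that $q_\fn^{1/\omega}\geq(\log q_\fn)^{1/2}$ for
large $q_\fn$. This is clear if $\omega\leq(\log q_\fn)^{2/3}$. In general, at most $[F:\Q]$
primes have a given norm, so $q_\fn\geq\omega!/[F:\Q]^\omega$ and
$q_\fn^{1/\omega}\geq\omega/(3[F:\Q])$. This covers the case $\omega>(\log q_\fn)^{2/3}$.
\end{proof}

\section{Some comments}\label{sec:comments}
For fixed $A$ and squarefree $\fn$, Theorem~\ref{thm:main} reads
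\[
|\cF^{\leq A}(\fn)|=O(q_\fn^{\,d-r+\eps}).
\]
Any improvement of the exponent $d-r$ would have to contain new information on Serre's
original family. Indeed, take $G=\PGL_2$ over $\Q$ and a large prime level $n$. The local
component at $n$ of a newform on $\Gamma_0(n)$ is an unramified twist of the Steinberg
representation, so the newform is counted $n$ times in $\cF(n)$. An exponent smaller than
$d-r=2$ would then give a power saving for the number of newforms on $\Gamma_0(n)$ with
coefficient field of bounded degree. Our argument cannot give this, since those local
components have field of rationality $\Q$.

The proof uses the field of rationality only through the components $\pi_v$ with
$v\mid\fn$. One may instead consider the subfield $\Q(\pi^\fn)\subseteq\Q(\pi)$ defined by
the finite components away from $\fn$. For general linear groups the two fields agree, by
Clozel's theorem that the conjugates of $\pi_f$ are again cuspidal \cite[Thm.~3.13]{Clo90}
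and by strong multiplicity one. For other groups this argument is not available. Does
Corollary~\ref{cor:main} still hold with $\Q(\pi^\fn)$ in place of $\Q(\pi)$?

\end{document}
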